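\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1 \rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\begin{document}

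\title[Collapse of the ground state]{Finite time collapse of the ground state\\ for the critical Klein-Gordon and wave equations\\ in six and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing energy-critical wave and Klein-Gordon equations have finite time {\it type II} blow-up in every dimension $d\ge6$. It occurs for radial $C_c^\I$ data with energy arbitrarily close to that of the ground state. For the Klein-Gordon equation the collapse cannot be avoided: every radial solution in $H^{3/2}\times H^{1/2}$ which stays near the massless ground states blows up in finite time. The mechanism is the time oscillation due to the mass term, which Ibrahim, Masmoudi and Nakanishi used to exclude concentration on the threshold energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns blow-up with bounded energy norm for
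\EQ{\label{eq}
 \ddot u-\De u+\mu u=f(u):=|u|^{p-1}u,\quad p:=\frac{d+2}{d-2},\quad u:\R^{1+d}\to\R,}
in dimensions $d\ge6$. It is the Klein-Gordon equation (NLKG) if $\mu=1$ and the wave equation (NLW) if $\mu=0$. The conserved energy is
\EQ{
 E(u):=\int_{\R^d}\frac{|\dot u|^2+|\na u|^2+\mu u^2}{2}-\frac{|u|^{p+1}}{p+1}\,dx.}
NLW has the static ground state $W$, with energy $m$, and its rescalings $W_\la$. They do not solve NLKG, but $m$ is the threshold energy for both equations.

Below $m$, the solutions either scatter or blow up, by Kenig and Merle \cite{KM} for NLW with $d\le5$ and by Ibrahim, Masmoudi and Nakanishi \cite{IMN1} for NLKG. On the threshold, NLW has solutions converging to $W$ \cite{DM,LZ}, whereas for NLKG the dichotomy remains valid \cite{IMN2}.

Above $m$, a solution may blow up in finite time while its energy norm stays bounded, which is called type II blow-up. For NLW it was constructed by Krieger, Schlag and Tataru \cite{KST} for $d=3$ (see also \cite{KS}), by Hillairet and Rapha\"el \cite{HR} for $d=4$, by Jendrej \cite{J1} for $d=5$, and by Samuelian \cite{Sa} with a continuum of rates for $d=4,5$. For $d\ge6$, the soliton resolution theorems \cite{DKM,CDKM,JL} describe what a radial type II blow-up must look like, but its existence has remained open. The two-bubble solution of \cite{J2} for $d=6$ concentrates in infinite time, and \cite{Sa} records that no finite time example is known in that dimension. We know of none for $d\ge7$ either, or for NLKG with $d\ge6$. For the critical heat equation with $d\ge7$, type II blow-up near the ground state is impossible \cite{CMR}.

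We will prove that type II blow-up exists for both equations and all $d\ge6$. The idea comes from \cite{IMN2}. There, a threshold solution of NLKG which keeps concentrating is shown to satisfy $\ddot y\le-cy$ with $y=\|u\|_{L^2}^2$, and Sturm's comparison gives a contradiction. Above the threshold that inequality is lost, since $y$ also measures the radiation. The oscillation survives, however, in the scale of the ground state. Formally, the ansatz $u=W_{\la(t)}$ gives $\ddot\la+c\mu\la=0$ with $c>0$, or
\EQ{\label{formal}
 \dot\be=-\be^2-c\mu,\qquad \be:=\dot\la/\la.}
Thus $\la$ should reach zero in finite time, always if $\mu=1$, and when it is initially decreasing if $\mu=0$. The effect which excludes concentration on the threshold now forces it.

The main difficulty is the remainder $g=u-W_\la$. The energy bounds its contribution to \eqref{formal} only by $\la^{-2}\|\na g\|_{L^2}^2$, which is useless as $\la\to0$. We bound the time integral of that contribution by a local decay estimate at the level of $\dot H^{3/2}$. This level has the scaling of \eqref{formal}. Moreover, any small potential of size $|x|^{-2}$ is a perturbation there, however rough in time. This takes care of the low regularity of $f$, and we need neither an approximate solution nor the rate of blow-up.

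The combination of a Riccati equation with a higher order Morawetz estimate is due to Rodnianski and Sterbenz \cite{RS} and Rapha\"el and Rodnianski \cite{RR}, for wave maps and Yang-Mills fields. They use the Bogomolny factorization to obtain a repulsive potential. That factorization is absent here, and the linearized operator has a negative eigenvalue. Instead we freeze the scale on long windows of time and use the resolvent on each of them. Local decay under slowly varying perturbations has been studied in a general setting in \cite{MST}.

\subsection{Ground state and the linearized operator}
Let $r:=|x|$ and
\EQ{
 W:=\Big(1+\frac{r^2}{d(d-2)}\Big)^{-\frac{d-2}{2}},\quad \La:=\frac{d-2}{2}+x\cdot\na,\quad \psi:=\La W.}
For any function $\phi$ we write $\phi_\la:=\la^{-(d-2)/2}\phi(x/\la)$. The $L^2(\R^d)$ norm and the bilinear $L^2$ pairing are denoted by $\|\cdot\|$ and $\LR{\cdot|\cdot}$. Integration by parts gives
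\EQ{\label{La sign}
 \LR{W|\psi}=-\|W\|^2,\qquad \LR{\psi|\La\psi}=-\|\psi\|^2.}
Let $V:=f'(W)=O(\LR{r}^{-4})$ and $L:=-\De-V$. Then $L\psi=0$, and $\psi$ changes sign once. Hence on radial functions $L$ has exactly one negative eigenvalue $-e_0^2$. Its normalized eigenfunction $Y$ decays exponentially and is orthogonal to $\psi$. We fix radial $Z,\zeta\in C_c^\I(\R^d)$ with
\EQ{
 \LR{Z|\psi}=1,\qquad \LR{\zeta|Y}=1,\qquad \LR{\zeta|\psi}=0.}
The form $\LR{Lg|g}+2e_0^2\LR{g|Y}^2$ on radial $\dot H^1$ is a nonnegative compact perturbation of $\|\na g\|^2$, with the null space $\R\psi$. Therefore
\EQ{\label{coer}
 \LR{g|Z}=0\implies\|\na g\|^2\lec\LR{Lg|g}+2e_0^2\LR{g|Y}^2.}
For $\vec\fy=(\fy_0,\fy_1)\in H^1\times L^2$, the distance to the ground states is
\EQ{
 \dist(\vec\fy):=\inf_{\la>0}\big(\|\na(\fy_0-W_\la)\|^2+\mu\|\fy_0\|^2+\|\fy_1\|^2\big)^{1/2}.}

\subsection{Main result}
We use the standard Cauchy theory \cite{Na,BCLPZ,IMN1}. Any data in $H^1\times L^2$ give a unique maximal solution $\vec u=(u,\dot u)\in C([0,T_+);H^1\times L^2)$, with $u\in L^{2(d+1)/(d-2)}_{t,x}$ on compact time intervals. On those intervals it depends continuously on the data. It exists on any interval where the free solution with the same data is small in $L^{2(d+1)/(d-2)}_{t,x}$, the required smallness depending only on a bound for the energy norm.

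We call data, and the corresponding solution, {\it regular} if the data are radial and belong to $H^{3/2}\times H^{1/2}$.

\begin{theorem}\label{main}
Let $d\ge6$. There are $\e_0,K>0$ with the following property. Let $0<\e\le\e_0$, and let $\vec\fy$ be regular data satisfying one of the following.
\begin{enumerate}
\item $\mu=1$ and $\|\na(\fy_0-W_{\la_0})\|+\|\fy_0\|+\|\fy_1\|\le\e$ for some $\la_0>0$.
\item $\mu=0$, $\|\vec\fy-(W,0)\|_{H^{3/2}\times H^{1/2}}\le\e$ and $\LR{\fy_1|\psi}\ge K\e^2$. In this case let $\la_0:=1$.
\end{enumerate}
Then for some $|a|\le K\e$, the solution of \eqref{eq} with the data $(\fy_0,\fy_1+a\la_0^{-1}\zeta_{\la_0})$ has $T_+<\I$. It is bounded in $H^1\times L^2$, and there is $\la(t)>0$ such that for $0\le t<T_+$,
\EQ{\label{concl}
 \|\na(u(t)-W_{\la(t)})\|+\|\dot u(t)\|\le K\e,\qquad \la(t)\le K\e(T_+-t).}
\end{theorem}

The assumptions hold for smooth cut-offs of $(W_{\la_0},0)$ with $\la_0\ll\e$ in case (1), and of $(W,c\e\psi)$ with a small fixed $c>0$ in case (2). Hence both equations have type II blow-up from $C_c^\I$ data with energy arbitrarily close to $m$. The parameter $a$ serves only to suppress the linear instability of $W$. For NLKG there is no other way to escape the collapse.

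\begin{theorem}\label{rigid}
Let $d\ge6$ and $\mu=1$. There is $\de>0$ such that if $u$ is a regular solution with $\dist(\vec u(t))\le\de$ on $[t_0,T_+)$ for some $0\le t_0<T_+$, then $T_+<\I$.
\end{theorem}

There is no restriction on the size of the $H^{3/2}\times H^{1/2}$ norm in Theorem \ref{rigid}. We do not decide whether it holds for all finite energy data, and we do not determine the exact rate of $\la(t)$.

\subsection{Notation and some preliminary estimates}
Implicit constants depend only on $d$. Let $\om:=(\mu-\De)^{1/2}$. Let $X$ and $X_*$ be the completions of radial $C_c^\I(\R^d)$ in the norms
\EQ{
 \|\phi\|_X:=\|r^{-1}\na\phi\|,\qquad\|\phi\|_{X_*}:=\|r\na\phi\|.}
We also use the weaker norms $\|\phi\|_{X_\la}:=\la^{-1}\|\LR{r/\la}^{-3/2}\na\phi\|$. For any $R\ge1$,
\EQ{\label{loc tail}
 \|\phi\|_{X_\la}\le\|\phi\|_X,\qquad \|\phi\|_{X_\la}\le\|r^{-1}\na\phi\|_{L^2(r\le R\la)}+R^{-1/2}\|\phi\|_X.}
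Since $d\ge6$, we have the Hardy inequalities
\EQ{\label{Hardy}
 \|r^{-2}\phi\|\lec\|\phi\|_X,\qquad\|\phi\|\lec\|\phi\|_{X_*},\qquad\|\LR{r}^{-5/2}\phi\|\lec\|\phi\|_{X_1}.}

Let $\mathcal R(z):=(-\De-z)^{-1}$. By Kato and Yajima \cite{KY},
\EQ{\label{KY}
 \sup_{z\in\C\setminus[0,\I)}\|r^{-1}\mathcal R(z)r^{-1}\|_{L^2\to L^2}<\I.}
Since $\mathcal R(z)$ commutes with $\na$, it is uniformly bounded from $X_*$ to $X$. On test functions it is continuous up to the real axis from either side. So the boundary values $\mathcal R_\pm(z):X_*\to X$, $z\in\R$, are uniformly bounded and weakly continuous in $z$.

Let $G(t,x)$ be the retarded fundamental solution of $\p_t^2-\De+\mu$, and let $\cG$ be the space-time convolution with it. Inside the light cone, with $\varrho:=(t^2-r^2)^{1/2}$, it is a constant multiple of $\varrho^{1-d}$ if $\mu=0$, and of $\varrho^{-(d-1)/2}J_{-(d-1)/2}(\varrho)$ if $\mu=1$. Hence
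\EQ{\label{kernel}
 |G(t,x)|\lec t^{1-d}+\mu t^{-d/2}\qquad(r\le t/2).}

\begin{lemma}[free local decay]\label{free}
If $\ddot w-\De w+\mu w=F$ with radial data and source, then for $0<T\le\I$,
\EQ{
 \|w\|_{L^2(0,T;X)}\lec\|\om^{3/2}w(0)\|+\|\om^{1/2}\dot w(0)\|+\|F\|_{L^2(0,T;X_*)}.}
\end{lemma}
\begin{proof}
The Fourier-Laplace transform in $t$ turns $\cG$ into $\mathcal R(\tau^2-\mu)$. So the bound on $\cG F$ follows from \eqref{KY} and Plancherel. The spectral density of $\om$ at $\tau$ is $2\tau$ times that of $-\De$ at $\tau^2-\mu$. Hence \eqref{KY} and Kato's theorem on smooth operators \cite{Ka} give (cf.~\cite{DA})
\EQ{\label{smooth}
 \|r^{-1}e^{\pm it\om}\phi\|_{L^2_{t,x}}\lec\|\om^{1/2}\phi\|.}
Apply this to the gradient of the data.
\end{proof}

\begin{lemma}[propagation of regularity]\label{reg}
If $u$ is a regular solution and $T<T_+$, then $\vec u(T)$ is regular and $u\in L^2(0,T;X)$.
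\end{lemma}
\begin{proof}
Let $\nu:=2(d+1)/(d-1)$, and let $v$ be a difference quotient of $u$ in $x$. Then $v\in L^\nu_{t,x}$ on $[0,T]$ by Sobolev, and $\ddot v-\De v+\mu v=Uv$, where $|U|$ is bounded by $|u|^{p-1}$ plus its translate, up to a constant. So $U$ is small in $L^{(d+1)/2}_{t,x}$ on short time intervals, uniformly in the step size. The Strichartz estimate \cite{St} bounds $\|v\|_{L^\nu_{t,x}}$ and $\sup_t(\|\om^{1/2}v\|+\|\om^{-1/2}\dot v\|)$ by the initial value of the latter plus $\|Uv\|_{L^{\nu'}_{t,x}}$. By H\"older and a subdivision of $[0,T]$, all these norms are uniformly bounded. Since $\nu'<2$, the dual Strichartz estimate, \eqref{smooth} and the Christ-Kiselev lemma \cite{CK} bound $\|r^{-1}v\|_{L^2_{t,x}}$ as well. Let the step size tend to zero.
\end{proof}

\section{Trapping near the ground states}
\subsection{Modulation}
Let $u$ be a radial solution with $\dist=\dist(\vec u(t))$ small. The implicit function theorem gives a unique decomposition
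\EQ{\label{mod}
 u=W_\la+g,\qquad\LR{g|Z_\la}=0,\qquad\|\na g\|\lec\dist,}
where $\la$ depends continuously on $u\in\dot H^1$. It is $C^2$ in $t$, because $u\in C^2_tH^{-1}_x$. Let $\be:=\dot\la/\la$, so that $\p_t\phi_\la=-\be(\La\phi)_\la$ for any fixed $\phi$. Differentiating the orthogonality gives
\[
 \be\big(\la^2-\LR{g|(\La Z)_\la}\big)=-\LR{\dot u|Z_\la}.
\]
Also $\la^2\lec\int_{r<\la}W_\la^2dx\lec\|u\|^2+\la^2\|\na g\|^2$. Hence
\EQ{\label{mod bd}
 |\dot\la|+\|\dot g\|+\mu\la+\mu\|g\|\lec\dist.}
Let $L_\la:=-\De-f'(W_\la)$ and $N:=f(u)-f(W_\la)-f'(W_\la)g$. Then
\EQ{\label{eq u}
 \ddot u=-L_\la g+N-\mu u.}
Since $1<p\le2$, we have
\EQ{\label{N}
 |N|\lec\min(|g|^p,\,W_\la^{p-2}g^2).}

\subsection{Choice of the unstable direction}
The next lemma is the usual topological shooting argument (cf.~\cite{CMM,HR}, and \cite{KNS} for the center-stable manifold of NLW with $d=3,5$).

\begin{lemma}\label{shoot}
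Let $\vec\fy\in H^1\times L^2$ be radial, with
\[
 \|\na(\fy_0-W_{\la_0})\|+\mu\|\fy_0\|+\|\fy_1\|\le\e
\]
for some $\la_0>0$ and a sufficiently small $\e>0$. Then there is $a=O(\e)$ such that the solution with the data $(\fy_0,\fy_1+a\la_0^{-1}\zeta_{\la_0})$ satisfies $\dist(\vec u(t))\lec\e$ on $[0,T_+)$.
\end{lemma}
\begin{proof}
Let $k_\pm:=\la^{-1}\LR{\dot u|Y_\la}\pm e_0\la^{-2}\LR{g|Y_\la}$. From \eqref{mod bd}--\eqref{N} and $\LR{\psi|Y}=0$ we get
\EQ{\label{k}
 \la\dot k_\pm=\pm e_0k_\pm+O(\dist^2).}
The expansion
\[
 2(E(u)-m)=\|\dot u\|^2+\mu\|u\|^2+\LR{L_\la g|g}+O(\dist^{p+1})
\]
and \eqref{coer} give $|E(u)-m|\lec\dist^2\lec|E(u)-m|+k_+^2+k_-^2$.

The value $\la(0)=\la_0(1+O(\e))$ is independent of $a$, and $k_+(0)$ is an affine function of $a$ with slope $1+O(\e)$. Let $I$ be the interval of those $a$ for which $|k_+(0)|\le\e$. For $a\in I$ we have $|a|+\dist(\vec u(0))\lec\e$.

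As long as $|k_+|\le\e$ and $\dist$ is small, we have $\dist^2\lec\e^2+k_-^2$. By \eqref{k}, $|k_-|$ is then decreasing whenever $|k_-|\ge\e$. By continuity, $\dist\lec\e$ as long as $|k_+|\le\e$. By \eqref{k} again, $|k_+|$ has a positive derivative at the first time when it equals $\e$.

Therefore the two sets of $a\in I$ for which $k_+$ first reaches $\e$, respectively $-\e$, at a time in $[0,T_+)$ are open in $I$. They are disjoint, and each contains an endpoint. So some $a\in I$ belongs to neither.
\end{proof}

\section{Local decay of the remainder}
In this section and in \S\S\ref{osc}--\ref{ode}, $u$ is a regular solution with
\EQ{\label{trap}
 T_+=\I,\qquad\dist(\vec u(t))\le\de\ll1\quad\text{for all }t\ge0.}
We put
\EQ{
 D(t):=\|g(t)\|_X,\qquad\cD:=\|\om^{3/2}g(0)\|+\|\om^{1/2}\dot g(0)\|.}
Then $\cD<\I$, and $D\in L^2_{loc}[0,\I)$ by Lemma \ref{reg}.

\subsection{Equation of the remainder}
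Define
\EQ{
 \cV_\la\phi:=f'(W_\la)\phi+\la^{-4}\LR{\phi|(LZ)_\la}\psi_\la,\qquad\cV:=\cV_1.}
The decay of $V$ and $\psi$, together with \eqref{Hardy} and scaling, gives
\EQ{\label{V}
 \|\LR{r/\la}^{1/2}\cV_\la\phi\|+\la\|\LR{r/\la}^{3/2}\na\cV_\la\phi\|+\la^{-3}|\LR{\phi|Z_\la}|\lec\|\phi\|_{X_\la}.}
In particular $\|\cV_\la\phi\|_{X_*}\lec\|\phi\|_{X_\la}$. The derivatives of $\cV_\la$ and $Z_\la$ in $\log\la$ have the same form as $\cV_\la$ and $Z_\la$. Hence for $\la\sim\ka$,
\EQ{\label{V diff}
 \|(\cV_\la-\cV_\ka)\phi\|_{X_*}+\ka^{-3}|\LR{\phi|Z_\la-Z_\ka}|\lec|\la/\ka-1|\,\|\phi\|_X.}

\begin{lemma}\label{eq g}
We have $\ddot g-\De g+\mu g=\cV_\la g+F$, where
\EQ{\label{F}
 \|F\|_{X_*}\lec\de^{p-1}D+\de(|\be|+\mu).}
\end{lemma}
\begin{proof}
By \eqref{eq u},
\EQ{\label{g raw}
 \ddot g+L_\la g+\mu g=N-\mu W_\la+\dot\be\psi_\la-\be^2(\La\psi)_\la.}
For $w>0$ and $h\in\R$, we have $|f'(w+h)-f'(w)|\lec|h|^{p-1}$. Considering $|h|\le w/2$ and $|h|>w/2$ separately, we also have
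\[
 |f'(w+h)-f'(w)-f''(w)h|\lec|h|^p/w.
\]
Since $|\na W_\la|\lec W_\la/r$, it follows that $|\na N|\lec|g|^{p-1}(|\na g|+|g|/r)$. The radial Sobolev inequality gives $|g|^{p-1}\lec\de^{p-1}r^{-2}$. Thus
\[
 \|N\|+\|N\|_{X_*}\lec\de^{p-1}D.
\]
Next, differentiate $\LR{g|Z_\la}=0$ twice and insert \eqref{g raw}. Using \eqref{mod bd}, we obtain
\[
 (1+O(\de))\dot\be=\la^{-4}\LR{g|(LZ)_\la}+O\big(\be^2+\mu+\la^{-1}(\de|\be|+\de^{p-1}D)\big).
\]
The first term on the right is $O(D/\la)$. Finally, the $X_*$ norms of $W_\la$, $\psi_\la$ and $(\La\psi)_\la$ are $O(\la)$, and $\la(\be^2+\mu)\lec\de(|\be|+\mu)$. These estimates imply \eqref{F}.
\end{proof}

\subsection{Fixed scale}
\begin{lemma}\label{res}
For all $z\ge-e_0^2/2$, both signs, and all complex valued $\phi\in X$,
\EQ{
 \|\phi\|_X\lec\|\phi-\mathcal R_\pm(z)\cV\phi\|_X+|\LR{\phi|Z}|.}
\end{lemma}
\begin{proof}
Suppose not. Then for one of the signs there are $z_n$ and $\phi_n$ with $\|\phi_n\|_X=1$, $\LR{\phi_n|Z}\to0$ and $\phi_n-w_n\to0$ in $X$, where $w_n:=\mathcal R_\pm(z_n)\cV\phi_n$. Since $\|w_n\|_X\lec\|\phi_n\|_{X_1}$, we have $\|\phi_n\|_{X_1}\gtrsim1$ for large $n$.

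For $z\ge1$, the operator $\LR{r}^{-3/2}\mathcal R_\pm(z)\LR{r}^{-3/2}$ has the norm $O(z^{-1/2})$ on $L^2$, see \cite{Ag}. So if $z_n\to\I$ along a subsequence, then \eqref{V} gives $\|w_n\|_{X_1}\to0$, a contradiction. Hence we may assume $z_n\to z$.

By elliptic regularity, $w_n$ is bounded in $H^3_{loc}$. By \eqref{loc tail}, a subsequence of $\phi_n$ converges in $X_1$ to some $0\ne\phi\in X$. Then $\cV\phi_n\to\cV\phi$ in $X_*$, and so
\[
 \phi=\mathcal R_\pm(z)(V\phi+b\psi),\qquad b:=\LR{\phi|LZ},\qquad\LR{\phi|Z}=0.
\]

Let $z\ne0$. Since $\psi\in X_*\cap H^2$, we have $\psi=\mathcal R_\pm(z)(V\psi-z\psi)$. Hence $\tilde\phi:=\phi+b\psi/z$ satisfies $\tilde\phi=\mathcal R_\pm(z)V\tilde\phi$ and $\LR{r}^2V\tilde\phi\in L^2$. It follows that $\tilde\phi\in H^2$ and $L\tilde\phi=z\tilde\phi$. This is immediate for $z<0$, and is Agmon's theorem \cite{Ag} for $z>0$. As $L$ has no eigenvalue in $[-e_0^2/2,0)\cup(0,\I)$, we get $\phi=-b\psi/z$.

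Let $z=0$. Then $\phi$ is smooth and $L\phi=b\psi$, so
\[
 r^{d-1}(\phi\psi'-\phi'\psi)=b\int_0^r\psi^2\varrho^{d-1}d\varrho.
\]
Since $\phi\in X$, we have $r^{d/2-2}|\phi|+r^{d/2-1}|\phi'|\to0$ along a sequence $r\to\I$. The left side tends to zero along it. Hence $b=0$, and the Wronskian vanishes identically.

In both cases $\phi\in\C\psi$. Then $\LR{\phi|Z}=0$ implies $\phi=0$, a contradiction.
\end{proof}

Let $\ka>0$ with $\mu\ka^2\le e_0^2/2$. Let $q\in L^2(\R;X_*)$ have compact support in time, and let $w=\cG q$. Then $w\in L^2(\R;X)$, and its Fourier transform in $t$ is $\mathcal R_\pm(\tau^2-\mu)\hat q(\tau)$, the sign being determined by that of $\tau$. Rescaling $\ka$ to $1$ changes the mass coefficient to $\mu\ka^2$. So Lemma \ref{res} and Plancherel give
\EQ{\label{frozen}
 \|w\|_{L^2(\R;X)}\lec\|q-\cV_\ka w\|_{L^2(\R;X_*)}+\ka^{-3}\|\LR{w|Z_\ka}\|_{L^2(\R)}.}

\subsection{Moving scale}
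We introduce the rescaled time $s(t):=\int_0^t\la(t')^{-1}dt'$. By \eqref{mod bd}, it maps $[0,\I)$ onto itself, and
\EQ{\label{slow}
 |\p_s\log\la|=|\dot\la|\lec\de.}
For any interval $J\subset\R$, we write
\[
 \|h\|_J^2:=\int_{t\ge0,\ s(t)\in J}h(t)^2dt.
\]
The next estimate looks a little into the future. This is necessary because of the unstable mode.

\begin{proposition}\label{LED}
For any $\eta>0$ there is $\ell\ge1$ such that if $\de$ is small enough, depending on $\eta$ and $\ell$, then for all $S\ge0$,
\EQ{
 \|D\|_{[0,S]}^2\le C\cD^2+\eta\,\|D+|\be|+\mu\|_{[0,S+\ell]}^2,}
where $C$ depends only on $d$.
\end{proposition}
\begin{proof}
We choose $1\ll R\ll\ell\ll1/\de$ in this order. Implicit constants are independent of these parameters, and $o(1)$ denotes a constant which can be made arbitrarily small by their choice.

{\it Step 1: Localizing the source.} Let $\theta$ be a smooth radial cut-off, equal to $1$ for $r\le1/2$ and to $0$ for $r\ge1$. Put $q:=\theta(x/R\la)\cV_\la g$ for $t\ge0$, and $q:=0$ for $t<0$. By \eqref{V},
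\EQ{\label{q}
 \|q\|_{X_*}\lec\|g\|_{X_\la}\le D,\qquad\|\cV_\la g-q\|_{X_*}\lec R^{-1/2}D.}
Let $g^0:=g-\cG q$ and $D_0:=\|g^0\|_X$. Lemmas \ref{free} and \ref{eq g} give
\EQ{\label{g0}
 \|D_0\|_{[0,S]}\lec\cD+o(1)\|D+|\be|+\mu\|_{[0,S]},}
\EQ{\label{D by loc}
 \|D\|_{[0,S]}\lec\|D_0\|_{[0,S]}+\big\|\|g\|_{X_\la}\big\|_{[0,S]}.}

{\it Step 2: Decay of the memory.} Let $\ka>0$ with $\mu\ka\le1$, let $\la':=\la(t')$, and suppose $t-t'\ge4R\max(\ka,\la')$. The function $r^{-1}$ has the $L^2$ norm $C(R\ka)^{(d-2)/2}$ on $\{r\le R\ka\}$, and $\na q(t')$ is supported in $\{r\le R\la'\}$. So \eqref{kernel} and Cauchy-Schwarz give
\EQ{\label{far}
 &\|r^{-1}\na G(t-t')*q(t')\|_{L^2(r\le R\ka)}\\
 &\qquad\lec R^{d-2}(\ka\la')^{\frac{d-2}{2}}\big[(t-t')^{1-d}+\mu(t-t')^{-\frac d2}\big]D(t')\\
 &\qquad\lec R^{d-2}\min(\ka,\la')^{\frac{d-2}{2}}(t-t')^{-\frac d2}D(t').}
Define
\[
 \cK D(t):=R^{d-2}\int_{0\le s(t')\le s(t)-\sqrt\ell}\min(\la(t),\la(t'))^{\frac{d-2}{2}}(t-t')^{-\frac d2}D(t')\,dt'.
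\]
By \eqref{slow}, $t-t'\gtrsim\sqrt\ell\max(\la(t),\la(t'))$ in this integral. Hence both the $t$-integral and the $t'$-integral of the kernel are $O(R^{d-2}\ell^{-(d-2)/4})$. By Schur's test,
\EQ{\label{Schur}
 \|\cK D\|_{[0,S]}\le o(1)\|D\|_{[0,S]}.}

{\it Step 3: One window.} For $\s>-\ell$, let
\[
 J:=[\s,\s+\ell],\quad J^-:=[\s-\sqrt\ell,\s],\quad J^+:=[\s+\ell-\sqrt\ell,\s+\ell].
\]
Let $\ka$ be the value of $\la$ at $s=\s+\ell$. Then $\la/\ka=1+O(\de\ell)$ on $J$. Put
\[
 w:=\cG(1_{s\in J}\,q),\qquad w^-:=\cG(1_{s<\s}\,q),
\]
so that $g=g^0+w^-+w$ on $J$, and let
\[
 B:=\|D_0\|_J+\|\cK D\|_J+\|D\|_{J^-}+\|D\|_{J^+}+o(1)\|D\|_J.
\]
Lemma \ref{free} gives $\|w\|_{L^2(\R;X)}\lec\|D\|_J$. Hence also
\[
 \big\|\|w^-\|_X\big\|_J\lec\|D\|_J+\|D_0\|_J.
\]

We estimate $w^-$ on $J$ by \eqref{loc tail}. The tail is controlled by the last inequality, with the factor $R^{-1/2}$. In the local part, we use Lemma \ref{free} for the source in $J^-$, and \eqref{far} for the earlier source. This gives
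\EQ{\label{past}
 \big\|\|w^-\|_{X_\ka}\big\|_J\lec B.}
We estimate $w$ after the window in the same way. The tail is at most $CR^{-1/2}\|D\|_J$, and the source in $J^+$ contributes at most $C\|D\|_{J^+}$. For the source in $J\setminus J^+$ we have $t-t'\gtrsim\sqrt\ell\,\ka$, so \eqref{far} and Young's inequality bound its local part by $o(1)\|D\|_J$. Thus
\EQ{\label{future}
 \big\|\|w\|_{X_\ka}\big\|_{[\s+\ell,\I)}\lec B.}

Now apply \eqref{frozen} to $w$, with the source $1_{s\in J}\,q$. Before the window its right side has no contribution. After the window the contribution is $O(B)$, by \eqref{V} and \eqref{future}. On the window, we use $\LR{g|Z_\la}=0$ to write
\begin{align*}
 q-\cV_\ka w&=(q-\cV_\la g)+(\cV_\la-\cV_\ka)g+\cV_\ka(g^0+w^-),\\
 \LR{w|Z_\ka}&=\LR{g|Z_\ka-Z_\la}-\LR{g^0+w^-|Z_\ka}.
\end{align*}
By \eqref{V}, \eqref{V diff}, \eqref{q} and \eqref{past}, the contribution is again $O(B)$. Hence $\|w\|_{L^2(\R;X)}\lec B$. Together with \eqref{past}, we obtain
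\EQ{\label{window}
 \big\|\|g\|_{X_\la}\big\|_J\lec B.}

{\it Step 4: Averaging the windows.} Square \eqref{window}, integrate over $-\ell<\s<S$, and divide by $\ell$. Each point of $[0,S]$ belongs to $J$ for a set of $\s$ of measure $\ell$. Any point belongs to $J$ for a measure at most $\ell$, and to $J^\pm$ for a measure at most $\sqrt\ell$. Using \eqref{Schur}, we get
\[
 \big\|\|g\|_{X_\la}\big\|_{[0,S]}^2\lec\|D_0\|_{[0,S+\ell]}^2+o(1)\|D\|_{[0,S+\ell]}^2.
\]
The conclusion follows from this, \eqref{g0} and \eqref{D by loc}.
\end{proof}

\section{Blow-up of the trapped solutions}
The rigorous substitute for $-\be$ in \eqref{formal} is
\EQ{
 P(t):=\LR{\dot u|\Psi}=-\be\|\psi\|^2+\LR{\dot g|\Psi},\qquad\Psi:=\la^{-2}\psi_\la.}
Both theorems will follow from the next statement.

\begin{proposition}\label{collapse}
There are $\de,C_*>0$, depending only on $d$, such that if a regular solution satisfies \eqref{trap}, then $\mu=0$ and $P(0)\le C_*\cD^2$.
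\end{proposition}

\subsection{Oscillation of the scale}\label{osc}
Let $H(t):=\|r^{-1}\dot g(t)\|$. Since $L_\la\psi_\la=0$, the equation \eqref{eq u} gives
\[
 \dot P=\LR{N|\Psi}-\mu\LR{W_\la+g|\Psi}-\be\la^{-2}\LR{\dot g-\be\psi_\la|((\La+2)\psi)_\la}.
\]
By \eqref{La sign}, the terms without $g$ add up to $\mu\|W\|^2+\be^2\|\psi\|^2$. We estimate the other three.

First, \eqref{N} and $|\psi|\lec W$ give
\[
 |\LR{N|\Psi}|\lec\int(\la+r)^{-4}g^2dx\lec D^2.
\]
Second, for $d\ge6$ we have
\EQ{\label{Psi}
 |\Psi|\lec(\la+r)^{-(d+2)/2}.}
Splitting at $r=1$, we obtain $\mu|\LR{g|\Psi}|\lec\mu(D+\|g\|)\lec\mu(D+\de)$.

Third, $r(\La+2)\psi\in L^2$. For $d\ge7$ this follows from its decay $O(r^{3-d})$. For $d=6$, the operator $\La+2=4+r\p_r$ annihilates the leading term $cr^{-4}$ of $\psi$, and the next term is $O(r^{-6})$. So the term containing $\dot g$ is $O(|\be|H)$.

Altogether, for some $c_0>0$,
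\EQ{\label{Ric}
 \dot P\ge c_0(\be^2+\mu)-C(D^2+H^2).}

To estimate $H$, let $h:=(r^2+\varrho^2)^{-1}$ with $\varrho>0$, and multiply the equation of Lemma \ref{eq g} by $hg$:
\[
 \LR{h\dot g|\dot g}=\p_t\LR{hg|\dot g}+\LR{\na(hg)|\na g}+\mu\LR{hg|g}-\LR{hg|\cV_\la g+F}.
\]
By \eqref{Hardy}, \eqref{V}, \eqref{F} and $\|r^{-1}g\|\lec\de$, the last three terms are $O(D^2+\de^2(\be^2+\mu))$, uniformly in $\varrho$. Moreover $|\LR{hg|\dot g}|\lec D$, while at $t=0$ the fractional Hardy inequality gives
\[
 |\LR{hg|\dot g}|\le\|r^{-3/2}g\|\,\|r^{-1/2}\dot g\|\lec\cD^2.
\]
Integrating and letting $\varrho\to0$, we get
\EQ{\label{H}
 \int_0^tH^2dt'\lec\cD^2+D(t)+\int_0^t[D^2+\de^2(\be^2+\mu)]dt'.}

\subsection{Proof of Proposition \ref{collapse}}\label{ode}
Let
\EQ{
 A:=\int_0^t(\be^2+\mu+D^2+H^2)\,dt',}
regarded as a function of either $t$ or $s$. Integrate \eqref{Ric}, and use \eqref{H} and Proposition \ref{LED}. For small $\de$, we obtain
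\EQ{\label{A}
 P(0)+c_1A(s)\le P(t)+C(D(t)+\cD^2)+C\eta A(s+\ell),}
where $c_1,C>0$ depend only on $d$. Fix $\eta$ so that $eC\eta\le c_1/2$. Then fix $\ell$ by Proposition \ref{LED}, and take $\de\ll1/\ell$ small enough for it.

For any $\rho\ge1$, split $\LR{\dot g|\Psi}$ at $r=\rho$. By \eqref{Psi} and $\|\dot g\|\lec1$, it is $O(H\Gamma^{1/2}+1/\rho)$, where $\Gamma:=\log(2+\rho/\la)$. Hence
\EQ{\label{P}
 |P|+D\lec(\dot A\,\Gamma)^{1/2}+1/\rho.}

We will absorb the last term of \eqref{A} by averaging over the future. For this we need a rough bound on $A$. By \eqref{mod bd} and \eqref{V},
\[
 |\be|+\mu+\|\cV_\la g\|_{X_*}\lec1/\la.
\]
So Lemmas \ref{free} and \ref{eq g} give $\|D\|_{[0,S]}\lec\cD+\|1/\la\|_{[0,S]}$, where we absorbed the term $\de^{p-1}D$. By \eqref{slow},
\[
 \|1/\la\|_{[0,S]}^2=\int_0^S\la^{-1}ds\le\la(0)^{-1}Se^{C\de S}.
\]
Apply \eqref{H} at a time with $s\in[S,S+1]$ where $D^2$ does not exceed its average over that interval. We conclude that
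\[
 A(S)\le C_u(1+S)e^{C\de S}.
\]
Here and below, $C_u$ denotes constants which may depend on $u$ and $\rho$.

For a function $h(s)$, let
\[
 \overline h(S):=\ell^{-1}\int_0^\I e^{-\s/\ell}h(S+\s)\,d\s.
\]
Since $\de\ell\ll1$, $\overline A$ is finite. It is $C^1$ and nondecreasing, and satisfies
\[
 A\le\overline A,\qquad\overline{A(\cdot+\ell)}\le e\overline A,\qquad\p_s\overline A=\overline{\la\dot A}.
\]
Also $\overline{\Gamma/\la}\lec\Gamma/\la$ by \eqref{slow}. So Cauchy-Schwarz gives
\[
 \overline{(\dot A\,\Gamma)^{1/2}}\le\big(\overline{\la\dot A}\big)^{1/2}\big(\overline{\Gamma/\la}\big)^{1/2}\lec\big(\Gamma\,\p_t\overline A\big)^{1/2}.
\]
Averaging \eqref{A} and using \eqref{P}, we find $C_*$, depending only on $d$, such that
\EQ{\label{y}
 y:=\frac{c_1}{2}\overline A+P(0)-C_*\cD^2-\frac{C_*}{\rho}\quad\text{satisfies}\quad y\le C(\Gamma\dot y)^{1/2}.}

Suppose that the proposition fails. If $\mu=1$, then $\overline A\ge t$, and we take $\rho=1$. If $P(0)>C_*\cD^2$, we take $\rho$ large. In either case $y(t_0)>0$ for some $t_0\ge1$. Since $y$ is nondecreasing, we have $1+A\le C_uy$ for $t\ge t_0$. Therefore
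\[
 \Gamma(t)\le\Gamma(0)+\int_0^t|\be|\,dt'\le\Gamma(0)+(tA)^{1/2}\le C_u(ty)^{1/2}.
\]
Inserting this into \eqref{y}, we get $\dot y\ge C_u^{-1}t^{-1/2}y^{3/2}$ for $t\ge t_0$. Then $y^{-1/2}$ reaches zero in finite time, which contradicts the finiteness of $\overline A$. \qed

\subsection{Proof of the theorems}
Theorem \ref{rigid} follows from Proposition \ref{collapse} applied to $u(t_0+\cdot)$, which is regular by Lemma \ref{reg}.

For Theorem \ref{main}, let $u$ be the solution given by Lemma \ref{shoot}. It is regular, and $\dist(\vec u(t))\lec\e$ on $[0,T_+)$. In case (1), $T_+<\I$ by Theorem \ref{rigid}. In case (2), we have $|\la(0)-1|+|\be(0)|+|a|\lec\e$, and so $\cD\lec\e$. Since $\LR{\zeta|\psi}=0$,
\[
 P(0)=\LR{\fy_1|\psi}+O(\e^2).
\]
The implicit constants are independent of $K$. Hence $P(0)>C_*\cD^2$ if $K$ is large, and Proposition \ref{collapse} implies $T_+<\I$.

The first bound in \eqref{concl} follows from \eqref{mod}. It also gives the bound in $H^1\times L^2$, because $\dot u$ is bounded in $L^2$ on a finite interval. Since $|\dot\la|\lec\e$, the limit $\la_*:=\lim_{t\to T_+}\la(t)$ exists.

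Suppose that $\la_*>0$. For $t$ close to $T_+$, the data $\vec u(t)$ are then $O(\e)$-close to $(W_{\la_*},0)$ in the norm $\|\om\fy_0\|+\|\fy_1\|$. By the Strichartz estimate, their free evolutions are $O(\e)$ in $L^{2(d+1)/(d-2)}_{t,x}$ on an interval whose length is independent of $t$. So $u$ extends beyond $T_+$, a contradiction. Hence $\la_*=0$, and $\la(t)\lec\e(T_+-t)$. \qed

\end{document}
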